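\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Bq}{\dot{B}^{0}_{2,q}}
\newcommand{\pf}{\noindent \emph{Proof:} }
\newcommand{\eop}{ $\Box$\vspace{3mm}}

\begin{document}
\title{Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation with data of infinite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We show that the defocusing quintic KdV equation is globally well-posed and scatters for large data in $\Bq(\R)$, for every $2 \le q < \infty$, with bounds that depend only on the norm of the data. The case $q = 2$ is Dodson's theorem. We also bound the $L^{8}_{t,x}$ norm of a solution of mass $M$ by $C_{\epsilon} \exp(M^{1+\epsilon})$.

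\section{Introduction}
This paper concerns real solutions of the defocusing generalized KdV equation
\begin{equation}\label{gkdv}
\partial_{t} u + \partial_{xxx} u = \partial_{x}(u^{5}), \qquad u(0) = u_{0}, \qquad x \in \R.
\end{equation}
The rescaling $u \mapsto \lambda^{1/2} u(\lambda^{3} t, \lambda x)$ maps solutions to solutions. The flow conserves the mass and the energy,
\begin{equation}
M(u) = \int u^{2} dx, \qquad E(u) = \int \tfrac{1}{2} u_{x}^{2} + \tfrac{1}{6} u^{6} \, dx,
\end{equation}
and the rescaling preserves $M$.

We work in critical spaces larger than $L^{2}$. Fix an even, smooth $\varphi$ with $0 \le \varphi \le 1$, equal to one on $[-1,1]$ and supported in $[-2,2]$. The letters $K, L, N$ denote elements of $2^{\mathbf{Z}}$. Let $P_{\le K}$ have symbol $\varphi(\xi/K)$, and write $f_{\le K} = P_{\le K} f$ and $f_{K} = P_{K} f = f_{\le K} - f_{\le K/2}$. The space $\Bq$ consists of the distributions $f = \sum_{K} f_{K}$ with
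\[
\| f \|_{\Bq} = \big\| \| f_{K} \|_{L^{2}} \big\|_{\ell^{q}_{K}} < \infty.
\]
These spaces increase strictly with $q$, and $\dot{B}^{0}_{2,2} = L^{2}$. When $q > 2$ the mass may diverge at both high and low frequencies, and neither conservation law controls the norm.

\begin{definition}[Scattering size]
For a time interval $I$ let
\[
\| f \|_{Z_{K}(I)} = K^{7/12} \| f \|_{L_{x}^{12} L_{t}^{3}(I \times \R)} + K^{-1/24} \| f \|_{L_{x}^{24/5} L_{t}^{12}(I \times \R)},
\]
and let $\| u \|_{Z^{q}(I)} = \big\| \| u_{K} \|_{Z_{K}(I)} \big\|_{\ell^{q}_{K}}$.
\end{definition}

\begin{definition}[Solution]
A solution on $I$ is a function $u \in C(I; \Bq)$ that has finite $Z^{q}$ norm on compact subintervals and satisfies the Duhamel form of $(\ref{gkdv})$. A global solution scatters if $e^{t \partial_{x}^{3}} u(t)$ converges in $\Bq$ as $t \to +\infty$ and as $t \to -\infty$.
\end{definition}

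\noindent The local and small data theory in $L^{2}$ is due to \cite{KPV}. Small data in $\dot{B}^{0}_{2,\infty}$ were treated in \cite{MR}; see also \cite{St}. Using the reduction of \cite{KKSV}, the Schr\"odinger result of \cite{D2}, and the monotonicity formula of \cite{Tao}, Dodson settled the problem for large data of finite mass.

\begin{theorem}[Data of finite mass, \cite{D1}]\label{tD}
For $u_{0} \in L^{2}$ the solution of $(\ref{gkdv})$ is global, and $\| u \|_{L_{x}^{5} L_{t}^{10}(\R \times \R)} \le C(M(u_{0}))$.
\end{theorem}

\noindent Later work covers higher defocusing powers in $H^{1}$ \cite{FLPV}, and the focusing equation below and near the mass of the ground state \cite{ZLL}, \cite{SR}. All of these large data results assume finite mass. We know of no large data scattering theorem for $(\ref{gkdv})$ without that assumption. Our main result removes it.

\begin{theorem}[Spacetime bounds in critical Besov spaces]\label{tmain}
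Let $2 \le q < \infty$. For every real $u_{0} \in \Bq$ the problem $(\ref{gkdv})$ has a unique global solution. This solution depends continuously on $u_{0}$, scatters, and satisfies
\begin{equation}\label{main}
\| u \|_{Z^{q}(\R)} \le C_{q}(\| u_{0} \|_{\Bq}).
\end{equation}
In particular,
\begin{equation}\label{main5}
\| u \|_{L_{x}^{5} L_{t}^{10}(\R \times \R)} \le C(\| u_{0} \|_{\dot{B}^{0}_{2,5}}).
\end{equation}
\end{theorem}

\noindent Most of the work goes into the following estimates, whose proof for smooth solutions does not use theorem \ref{tD} or concentration compactness.

\begin{theorem}[Explicit bounds]\label{texp}
Let $2 \le q < \infty$, $\epsilon > 0$, and $\| u_{0} \|_{\Bq} \le A$. Then
\begin{equation}\label{explicit}
\sup_{t} \| u(t) \|_{\Bq} \lesssim_{q} (1 + A)^{7q}, \qquad \big\| \| u_{K} \|_{L^{8}(\R \times \R)} \big\|_{\ell^{q}_{K}} \lesssim_{q, \epsilon} \exp(A^{q + \epsilon}).
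\end{equation}
\end{theorem}

\noindent For $q = 2$ the Littlewood--Paley inequality turns this into an explicit bound for a scale invariant Strichartz norm,
\[
\| u \|_{L^{8}(\R \times \R)} \lesssim_{\epsilon} \exp(M(u_{0})^{1 + \epsilon}).
\]

\noindent \textbf{Remark:} Both ranges of exponents in theorem \ref{tmain} are sharp. For $q = \infty$ there are nonzero self-similar solutions \cite{MR}. For these, the distance between $e^{t \partial_{x}^{3}} u(t)$ and $e^{t' \partial_{x}^{3}} u(t')$ is unchanged by $(t,t') \mapsto (8t, 8t')$, so they do not scatter. Next, $(\ref{main5})$ fails if the Besov index $5$ is replaced by $q > 5$. Take $u_{0} = n^{-1/q} \sum_{i \le n} K_{i}^{1/2} \psi(K_{i} x)$, with $0 \ne \hat{\psi} \in C_{0}^{\infty}(\R \setminus 0)$ and widely separated $K_{i}$. The free evolution has $L_{x}^{5} L_{t}^{10}$ norm $\sim n^{1/5 - 1/q}$, and by lemma \ref{lquint} the Duhamel term is smaller by a factor $O(n^{-4/q})$.\vspace{3mm}

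\noindent \textbf{Remark:} Two questions are not settled here. The function $C_{q}$ is not explicit, because the last step uses theorem \ref{tD}. Also, we do not treat data for which $\| P_{K} u_{0} \|_{L^{2}}$ tends to zero but lies in no $\ell^{q}$ with $q < \infty$.\vspace{3mm}

The danger is a frequency cascade that gathers mass from more and more scales. We exclude it with three estimates.

1. Where the energy of $u_{\le K}$ is much smaller than $K^{2}$, the flux across frequency $K$ obeys a recursion whose constants do not depend on the mass.

2. An interaction Morawetz estimate starts the recursion, at the cost of a fixed power of the mass involved. The recursion gains an arbitrary power of its small parameter, which is why every finite $q$ is allowed.

3. A counting argument shows that mass moving to lower frequencies must leave some mass behind along the way. Therefore a cascade has bounded range.

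The bilinear estimates are proved in physical space, in the manner of \cite{PV}, \cite{IT}, and \cite{TZ}. The use of frequency localized density--flux identities inside a frequency envelope bootstrap comes from \cite{IT}. The truncated energy is in the spirit of \cite{CKSTT}, and the recursion is related to the long time Strichartz estimates of \cite{D2}. The positivity behind the Morawetz estimate was found in \cite{Tao} and localized at a time dependent scale in \cite{D1}. We sharpen that localization so that it gives a bound which is global in time.

Section two contains the local theory, and section three the conservation laws and the recursion. Section four proves the Morawetz estimate. Section five bounds cascades, which gives theorem \ref{texp}. Section six completes the proof of theorem \ref{tmain}.

\section{Linear estimates}
Write $\langle K : L \rangle = \max(K/L, L/K)$. The following estimates are from \cite{KPV}; see also \cite[Lemma 2.1]{KKSV}.

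\begin{lemma}[Linear estimates]\label{llin}
If $(\partial_{t} + \partial_{x}^{3}) u = \partial_{x} F$, then
\[
\| u_{x} \|_{L_{x}^{\infty} L_{t}^{2}} + \| |\partial_{x}|^{-1/4} u \|_{L_{x}^{4} L_{t}^{\infty}} + \| |\partial_{x}|^{1/6} u \|_{L^{6}_{t,x}} \lesssim \| u(t_{0}) \|_{L^{2}} + \| F \|_{L_{x}^{1} L_{t}^{2}}.
\]
\end{lemma}

\noindent Let $U^{p}$, $V^{p}$ be the spaces of \cite{HHK} adapted to the Airy flow. The atoms of $U^{p}$ are the sums $\sum 1_{I_{i}}(t) e^{-t \partial_{x}^{3}} f_{i}$ with disjoint intervals $I_{i}$ and $\sum \| f_{i} \|_{L^{2}}^{p} \le 1$. Functions in $V^{2}$ are taken right continuous. Let $\| F \|_{DU^{2}}$ be the $U^{2}$ norm of the Duhamel integral of $F$. By \cite{HHK},
\[
U^{2} \subset V^{2} \subset U^{p} \quad (p > 2), \qquad \| F \|_{DU^{2}} \lesssim \sup_{\| \psi \|_{V^{2}} \le 1} \Big| \iint F \psi \Big|.
\]
If $f$ has frequency $|\xi| \sim K$, then lemma \ref{llin} and H\"older's inequality, applied to atoms, give
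\begin{equation}\label{emb}
\| f \|_{Z_{K}} + K^{1/6} \| f \|_{L^{6}_{t,x}} \lesssim \| f \|_{U^{3}} \lesssim \| f \|_{V^{2}}.
\end{equation}
Define $X^{q}$ and $DX^{q}$ like $Z^{q}$, with $U^{2}$ and $DU^{2}$ in place of $Z_{K}$.

\begin{lemma}[Quintilinear estimate]\label{lquint}
For $2 \le q \le \infty$,
\begin{equation}\label{quint}
\| \partial_{x}(f^{1} \cdots f^{5}) \|_{DX^{q}} \lesssim \| f^{1} \|_{Z^{q}} \prod_{i=2}^{5} \| f^{i} \|_{Z^{\infty}}.
\end{equation}
The terms in which the six dyadic frequencies, including that of the output, satisfy $K_{\max} > \Lambda K_{\min}$ obey this bound with an extra factor $\Lambda^{-1/48}$. Moreover, $\| u \|_{L_{x}^{5} L_{t}^{10}} \lesssim \| u \|_{Z^{5}}$.
\end{lemma}

\pf Pair with a $V^{2}$ function of frequency $K_{0}$. The two largest of the six frequencies are comparable. Put those two factors in $L_{x}^{12} L_{t}^{3}$ and the others in $L_{x}^{24/5} L_{t}^{12}$. This gives
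\[
\Big\| P_{K_{0}} \partial_{x} \prod_{i=1}^{5} f^{i}_{K_{i}} \Big\|_{DU^{2}} \lesssim \prod_{i=0}^{5} \Big( \frac{K_{i}}{K_{\max}} \Big)^{1/24} \prod_{i=1}^{5} \| f^{i}_{K_{i}} \|_{Z_{K_{i}}}.
\]
The sum of $\prod (K_{i}/K_{\max})^{1/48}$ over $K_{2}, \dots, K_{5}$ is $O(\langle K_{0} : K_{1} \rangle^{-1/48})$, which proves the first two claims. Next, $K^{1/6} \| u_{K} \|_{L^{6}_{t,x}} \lesssim \| u_{K} \|_{Z_{K}}$ by H\"older. So if $K_{1}$ is the largest frequency,
\[
\| u_{K_{1}} \cdots u_{K_{5}} \|_{L_{x}^{1} L_{t}^{2}} \lesssim \prod_{i} (K_{i}/K_{1})^{1/24} \| u_{K_{i}} \|_{Z_{K_{i}}}.
\]
Summing proves the last claim.\eop

\begin{theorem}[Local theory and stability]\label{tloc}
Let $2 \le q < \infty$. Each $u_{0} \in \Bq$ gives rise to a unique maximal solution $u$.

1. If $\| u \|_{Z^{q}(I)} \le S$ and $t_{0} \in I$, then $\| u \|_{X^{q}(I)} \lesssim \| u(t_{0}) \|_{\Bq} + S^{5}$. If $I$ is the whole lifespan, then $u$ is global and scatters.

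2. Suppose in addition that $\tilde{u} \in Z^{q}(I)$ solves the equation with a forcing term $F$, and that $\epsilon = \| (u - \tilde{u})(t_{0}) \|_{\Bq} + \| F \|_{DX^{q}(I)} \le \epsilon(S)$. Then $\| u - \tilde{u} \|_{X^{q}(I)} \le C(S) \epsilon$.

3. There is $\epsilon_{0} > 0$ such that $\sup_{K} \| P_{K} u_{0} \|_{L^{2}} \le \epsilon_{0}$ implies $\| u \|_{Z^{q}(\R)} \lesssim \| u_{0} \|_{\Bq}$.

4. If $u_{0} \in L^{2}$, then $\| u \|_{Z^{2}(\R)} \le C(M(u_{0}))$.
\end{theorem}

\pf The exponents in $Z^{q}$ are finite. So the norm is continuous in the endpoints of the interval, and $\sum_{i} \| u \|_{Z^{q}(I_{i})}^{p} \lesssim \| u \|_{Z^{q}(I)}^{p}$ for disjoint $I_{i} \subset I$ and $p = \max(q, 12)$. Existence, uniqueness, and parts 1 and 2 follow from $(\ref{quint})$ by contraction on intervals where the norm is small. For part 3 use $(\ref{quint})$ first with exponent $\infty$ and then with exponent $q$.

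For $q = 2$, lemma \ref{lquint} shows that our solution is the one in theorem \ref{tD}. By that theorem, lemma \ref{llin}, and H\"older's inequality,
\[
\| u \|_{Z^{\infty}(I)} \le C(M) \| |\partial_{x}|^{1/6} u \|_{L^{6}(I \times \R)}^{1/2} \le C'(M).
\]
Thus $\R$ splits into a number of intervals, depending only on $M$, on each of which the $Z^{\infty}$ norm is small. Apply $(\ref{quint})$ on each of them.\eop

\section{Local conservation of mass and energy}
Until the end of section five, $u$ is a solution with data in $H^{\infty}$. It is global and remains in $H^{\infty}$ by \cite{KPV}. We write $\| \cdot \|_{p}$ for the norm of $L^{p}(I \times \R)$, where $I$ is a compact interval. Let $\cA = \partial_{t} + \partial_{x}^{3}$.

\begin{definition}[Densities and currents]
\[
\rho(v) = v^{2}, \qquad j(v) = 3 v_{x}^{2} + \tfrac{5}{3} v^{6},
\]
\[
e(v) = \tfrac{1}{2} v_{x}^{2} + \tfrac{1}{6} v^{6}, \qquad k(v) = \tfrac{3}{2} v_{xx}^{2} + 10 v^{4} v_{x}^{2} + \tfrac{1}{2} v^{10}.
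\]
\end{definition}

\noindent If $\cA v = \partial_{x}(v^{5} + \phi)$, then direct calculation gives
\begin{equation}\label{laws}
\cA \rho = j_{x} + 2 v \phi_{x}, \qquad \cA e = k_{x} + v_{x} \phi_{xx} + v^{5} \phi_{x}.
\end{equation}
For any $f$ and $g$ we also have
\begin{equation}\label{prod}
\cA(fg) = 3 (f_{x} g_{x})_{x} + g \cA f + f \cA g.
\end{equation}

Let $f^{h} = f(\cdot + h)$. The symbol $\cL(f_{1}, \dots, f_{n})$ stands for any expression $\int f_{1}^{h_{1}} \cdots f_{n}^{h_{n}} d\mu(h)$, where $\mu$ is a time independent measure of total variation $O(1)$. For example, $u_{K} = K^{-1} \cL(\partial_{x} u_{\le K})$, and $u_{\le K} = \cL(u_{\le L})$ for $K \le L$. Put
\[
M_{K}(t) = M(u_{\le K}(t)), \qquad E_{K}(t) = K^{-2} E(u_{\le K}(t)).
\]
By Bernstein's inequality and $\| v \|_{L^{\infty}}^{4} \lesssim \| v \|_{L^{6}}^{3} \| v_{x} \|_{L^{2}}$,
\begin{equation}\label{EK}
\begin{gathered}
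\| u_{K} \|_{L^{2}_{x}}^{2} + K^{-2} \| u_{\le K} \|_{L^{\infty}_{x}}^{4} \lesssim E_{K}, \\
E_{K} \lesssim \sum_{L \le K} (L/K)^{2} \| u_{L} \|_{L^{2}_{x}}^{2} + \Big( \sum_{L \le K} (L/K)^{1/3} \| u_{L} \|_{L^{2}_{x}} \Big)^{6}.
\end{gathered}
\end{equation}

\begin{definition}[Interaction norms]
Fix a large absolute dyadic constant $C_{0} \ge 2^{20}$, and let $\cW(f,g) = f_{xx} g - f g_{xx}$. Define
\begin{align*}
\alpha_{K,L}^{2} &= \sup_{h} \iint u_{L}^{2} \, e(u_{\le K}^{h}) \, dx dt \qquad (L \ge C_{0} K), \\
\beta_{K} &= \max_{C_{0}^{-3} K \le K' \le K} \ \sup_{h} \ \langle Kh \rangle^{-10} K^{-1} \| \cW(u_{K}, u_{K'}^{h}) \|_{2}, \\
\gamma_{K} &= \sup_{h} \| u_{K} (u_{\le K}^{h})^{3} \|_{2}, \\
B_{K} &= \max \Big( \beta_{K}, \ \sup_{L \ge C_{0} K} (L/K)^{3/4} \alpha_{K,L} \Big),
\end{align*}
and set $Y_{K} = B_{K}^{2} + \gamma_{K}^{2}$ and $y_{K} = \| u_{K} \|_{8}^{8}$.
\end{definition}

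\noindent These quantities are scale invariant, so we often normalize one frequency to be $1$. Note that $y_{K} \lesssim \gamma_{K}^{2}$ and that $Y_{K}$ is subadditive in $I$. Since $u$ is smooth, $Y_{K}(I) \lesssim_{u} |I| \min(K, K^{-100})$ for $I$ in a bounded set of times.

\begin{definition}[Envelopes and weights]
An envelope is a sequence with $\cE_{K} \ge \sup_{I} E_{K}$ and $\frac{1}{4} \le \cE_{2K}/\cE_{K} \le 2^{1/5}$. A weight of order $s \ge 1$ is a positive sequence with $2^{-s} \le \omega_{2K}/\omega_{K} \le 2^{1/5}$. Given both, put
\[
\bB = \sup_{K} \frac{B_{K}^{2}}{\omega_{K}}, \qquad \Gamma = \sup_{K} \frac{\gamma_{K}^{2}}{\omega_{K}}, \qquad \Phi_{K} = (1 + \cE_{K}) \, \omega_{K} \big( (\bB \Gamma)^{1/2} + \Gamma \big).
\]
\end{definition}

\noindent These are finite because $u$ is smooth. Implicit constants may depend on $s$. If $L \sim 1$ and $z = u_{\le N}$ with $N \lesssim 1$, then
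\begin{equation}\label{oct}
\| \cL(u_{L}, z, z, z) \|_{2}^{2} \lesssim \omega_{1} \Gamma, \qquad \int_{I} \Big| \int \cL(u_{L}, z, \dots, z) dx \Big| dt \lesssim \| z \|_{\infty}^{n-8} \omega_{1} \Gamma,
\end{equation}
where the second expression has $n \ge 8$ factors in all. For the first bound, split $z$ into a part of frequency $\le L$ and boundedly many dyadic pieces, which are estimated in $L^{8}$. For the second, the frequencies sum to zero, so one of the factors $z$ also has frequency $\sim 1$. Now use the first bound twice.

\begin{lemma}[Frequency localized conservation laws]\label{lcons}
Let $v = u_{\le 1}$, $z = u_{\le C_{0}}$, and $H = u^{5} - z^{5}$. Let $f$ and $g$ be derivatives, of orders between $-1$ and $2$, of $u_{1}$ and of $u_{K'}^{h}$, where $C_{0}^{-3} \le K' \le 1$. Then
\begin{align*}
\cA(fg) &= \partial_{x}(3 f_{x} g_{x} + J) + G, \\
\cA e(v) &= \partial_{x}(k(v) + J) + G, \\
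\cA \rho(v) &= \partial_{x}(j(v) + J + 2 v P_{\le 1} H) + G.
\end{align*}
In each line $\| G \|_{1} \lesssim \Phi_{1}$, and $J$ is a sum of terms $\cL(u_{L}, z, \dots, z)$ with $2^{-9} \le L \le C_{0}$. These terms have six factors, or in the second line six or ten. In the first line the constants are $O(\langle h \rangle^{20})$.

In particular, the total variations of $E_{K}$ and $M_{K}$ on $I$ are $O(\Phi_{K})$.
\end{lemma}

\pf Use $(\ref{prod})$, and $(\ref{laws})$ with $\phi = P_{\le 1}(u^{5}) - v^{5}$. Substitute $u^{5} = z^{5} + H$.

\emph{Terms containing $H$.} We have $H = \sum_{L > C_{0}} (u_{\le L}^{5} - u_{\le L/2}^{5})$. Each summand is $u_{L}$ times a quartic expression. The part in which all four factors are $u_{\le L/64}$ has no frequencies in $[-2,2]$. So by $(\ref{oct})$,
\begin{equation}\label{hh}
H = \sum_{L > C_{0}} u_{L} g_{L} \quad \text{at frequencies } |\xi| \le 2, \qquad \| g_{L} \|_{2}^{2} \lesssim \omega_{L} \Gamma.
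\end{equation}
Let $T$ be a smooth multiplier supported in $[-2,2]$, possibly composed with a translation. If $F = \cL(v_{x})$ or $F = \cL(v,v,v)$, then
\[
\| F \cdot TH \|_{1} \lesssim \sum_{L > C_{0}} \alpha_{1,L} (\omega_{L} \Gamma)^{1/2} \lesssim \omega_{1} (\bB \Gamma)^{1/2}.
\]
This puts the terms containing $H$ into $G$ in the first two lines. In the third line, first write $v \partial_{x} P_{\le 1} H = \partial_{x}(v P_{\le 1} H) - v_{x} P_{\le 1} H$.

\emph{Sextic terms in $z$.} These have a smooth symbol $\sigma(\xi_{1}, \dots, \xi_{6})$, which we symmetrize. It vanishes when $\max |\xi_{i}| \le 1/11$. Let $\Xi = \sum \xi_{i}$. For the product of two multipliers of $u$, with symbols $a$ and $b$, the symbol on $\Xi = 0$ is a constant times
\[
\sum_{i} \xi_{i} m(\xi_{i}), \qquad m(\xi) = a(\xi) b(-\xi) + a(-\xi) b(\xi).
\]
The term $v \partial_{x}(v^{5})$ contributes zero there, and $v_{x} \partial_{x}^{2}(v^{5})$ contributes a multiple of $\prod \varphi(\xi_{i}) \sum \xi_{i}^{3}$. Write $\equiv$ for equality modulo smooth multiples of $\Xi$. Then $\sigma$ is equivalent to a sum of smooth multiples of expressions $\sum \xi_{i} m(\xi_{i})$ with $m$ even.

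Take a finite partition of unity on $\{ 1/20 \le \max |\xi_{i}| \le 2 C_{0} \}$. Near a point where $\Xi \ne 0$ we have $\sigma \equiv 0$. Consider a point where $\Xi = 0$, and label the variables so that $|\xi_{1}| \ge \dots \ge |\xi_{6}|$ there. We claim that nearby
\begin{equation}\label{null}
\sigma \equiv \sum_{i \ge 2} \xi_{i} (\xi_{i}^{2} - \xi_{1}^{2}) \sigma_{i}
\end{equation}
with smooth $\sigma_{i}$, where for each term that occurs some $l \notin \{ 1, i \}$ has $|\xi_{l}| \ge 1/300$.

If $|\xi_{3}| \ge |\xi_{1}|/10$ at the point, use $\sum \xi_{i} m(\xi_{i}) \equiv \sum \xi_{i} (m(\xi_{i}) - m(\xi_{1}))$ and the evenness of $m$, and take $l = 2$ or $l = 3$. Otherwise $|\xi_{2}| \ge \frac{3}{5} |\xi_{1}|$. The sum $\xi_{1} m(\xi_{1}) + \xi_{2} m(\xi_{2})$ is a smooth multiple of $\xi_{1} + \xi_{2} \equiv -\sum_{i \ge 3} \xi_{i}$, and $\xi_{i}^{2} - \xi_{1}^{2} \ne 0$ for $i \ge 3$. So $(\ref{null})$ holds with only the terms $i \ge 3$, and $l = 2$.

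The multiples of $\Xi$ give $\partial_{x} J$. Here we use that in a slot with $|\xi_{i}| \ge 1/300$ the function $z$ can be replaced by $\sum_{2^{-9} \le L \le C_{0}} u_{L}$. Each term of $(\ref{null})$ gives an average, against the kernel of $\sigma_{i}$, of products
\[
\cW(u_{L}^{h_{1}}, z_{x}^{h_{2}}) \, u_{L'}^{h_{3}} z^{h_{4}} z^{h_{5}} z^{h_{6}}, \qquad L, L' \sim 1.
\]
Split $z_{x}$ into $\partial_{x} u_{\le C_{0}^{-2}}$, for which we use $\alpha$, and dyadic pieces, for which we use $\beta$. This gives $\| \cW(u_{L}, z_{x}^{h'}) \|_{2} \lesssim \langle h' \rangle^{10} (\omega_{1} \bB)^{1/2}$. With $(\ref{oct})$, it shows that these terms belong in $G$. The tenth moment of the kernel is controlled by $14$ derivatives of $\sigma_{i}$, hence by $16$ derivatives of $a$ and $b$. This gives the stated dependence on $h$.

\emph{The term of degree ten.} Its symbol also vanishes for $\max |\xi_{i}| \le 1/11$. Away from $\Xi = 0$ it contributes to $\partial_{x} J$. Near $\Xi = 0$ two frequencies are at least $1/300$, so its $L^{1}$ norm is $O(\| z \|_{\infty}^{2} \omega_{1} \Gamma) = O(\Phi_{1})$.\eop

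\noindent We use the following form of the div--curl lemma in \cite{TZ}. If $\cA \varrho_{i} = \partial_{x} j_{i} + G_{i}$ and $m_{i} = \| \varrho_{i} \|_{L_{t}^{\infty} L_{x}^{1}}$ for $i = 1, 2$, then
\begin{equation}\label{divcurl}
\Big| \iint j_{1} \varrho_{2} - \varrho_{1} j_{2} \Big| \le 2 m_{1} m_{2} + m_{1} \| G_{2} \|_{1} + m_{2} \| G_{1} \|_{1}.
\end{equation}
To see this, differentiate $\iint_{y < x} \varrho_{1}(x) \varrho_{2}(y)$ in time. The third derivatives cancel.

\begin{proposition}[Bilinear estimates]
For $L \ge C_{0} K$,
\begin{equation}\label{alpha}
\alpha_{K,L}^{2} \lesssim (K/L)^{2} \big( \cE_{K} \cE_{L} + \cE_{K} \Phi_{L} + \cE_{L} \Phi_{K} + (1 + \cE_{K}) \omega_{L} \Gamma \big).
\end{equation}
For every $K$,
\begin{equation}\label{BK}
B_{K}^{2} \lesssim \cE_{K}^{2} + \cE_{K} \Phi_{K} + (1 + \cE_{K}) \omega_{K} \Gamma.
\end{equation}
\end{proposition}

\pf Let $f = L \partial_{x}^{-1} u_{L}$ and $v = u_{\le K}^{h}$. Apply $(\ref{divcurl})$ to $f^{2}$ and $e(v)$, and call the terms $J$ in their conservation laws $J_{f}$ and $J_{v}$. Then
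\begin{multline*}
3 L^{2} \iint u_{L}^{2} e(v) \le \iint f^{2} (k(v) + |J_{v}|) + \Big| \iint J_{f} e(v) \Big| \\ + C K^{2} (\cE_{K} \cE_{L} + \cE_{K} \Phi_{L} + \cE_{L} \Phi_{K}).
\end{multline*}
We have $\iint f^{2} v_{xx}^{2} \lesssim K^{2} \alpha_{K,L}^{2}$ with a constant independent of $C_{0}$ and $s$. After taking the supremum in $h$ this term is absorbed on the left, and this determines $C_{0}$. The other terms in the first integral are $O(K^{2} (1 + \cE_{K}) \gamma_{L}^{2})$. Since $e(v)$ has frequency at most $12K$, only the part of $J_{f}$ with two factors of frequency $\sim L$ contributes to the second integral. By $(\ref{EK})$ and $(\ref{oct})$ that integral is $O(K^{2} (1 + \cE_{K}) \omega_{L} \Gamma)$. This proves $(\ref{alpha})$. The slow growth of $\cE$ and $\omega$ then gives the part of $(\ref{BK})$ that concerns $\alpha$.

For $\beta_{1}$, integration by parts gives
\begin{multline*}
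\int \cW(p_{1}, p_{2}) p_{3} p_{4} = \int (p_{1} p_{3} \, p_{2}' p_{4}' - p_{1}' p_{3}' \, p_{2} p_{4}) \\ + \int (p_{1} p_{4} \, p_{2}' p_{3}' - p_{1}' p_{4}' \, p_{2} p_{3}).
\end{multline*}
Take $p_{1} = u_{1}$ and $p_{2} = u_{K'}^{h}$. Subtract the case $(p_{3}, p_{4}) = (p_{1}, p_{2}'')$ from the case $(p_{1}'', p_{2})$. This writes $\| \cW(p_{1}, p_{2}) \|_{2}^{2}$ as four terms, each of which is the quartic part of $(\ref{divcurl})$ for two densities of the type $fg$. The terms containing $J$ are bounded by $(\ref{oct})$. The total is $O(\langle h \rangle^{20} (\cE_{1}^{2} + \cE_{1} \Phi_{1} + \omega_{1} \Gamma))$.\eop

\noindent Let $U$ be the positive frequency part of $u_{K}$. The symbol of $\partial_{x} |U|^{2}$ is a smooth multiple of that of $\cW$, so $\| \partial_{x} |U|^{2} \|_{2} \lesssim \beta_{K}$. On an interval of length $\ell$ on which $\int |U|^{2} = \mu$, we have $\sup |U|^{6} \lesssim \mu \int (\partial_{x} |U|^{2})^{2} + (\mu/\ell)^{3}$. Hence, if at time $t$ every interval of length $\ell$ has $\int |U|^{2} \le \mu$, then
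\begin{equation}\label{GN}
\| u_{K}(t) \|_{L^{8}_{x}}^{8} \lesssim \mu^{2} \| \partial_{x} |U|^{2} \|_{L^{2}_{x}}^{2} + \ell^{-3} \| u_{K}(t) \|_{L^{2}_{x}}^{8}.
\end{equation}
Letting $\ell \to \infty$ gives
\begin{equation}\label{L8}
y_{K} \lesssim \cE_{K}^{2} \beta_{K}^{2}.
\end{equation}

\begin{proposition}[Recursion]\label{prec}
For each $s$ there is $\epsilon_{s} > 0$ with the following property. Suppose that for every $K$ either $Y_{K} \le \omega_{K}$, or else $\cE_{K} \le \epsilon_{s}$ and $\cE_{K}^{2} \le \omega_{K}$. Then $Y_{K} \lesssim \omega_{K}$ for every $K$.
\end{proposition}

\pf Let $K$ be of the second kind, and let $\theta \le 1/C_{0}$ be dyadic. Splitting $u_{\le K}$ at frequency $\theta K$, and using $(\ref{alpha})$ and $(\ref{L8})$,
\[
\gamma_{K}^{2} \lesssim \alpha_{\theta K, K}^{2} + C_{\theta} \max_{\theta K \le L \le K} y_{L} \lesssim \omega_{K} \big( \theta^{2} \Gamma + C_{\theta} (1 + \epsilon_{s} \bB + \epsilon_{s} \Gamma) \big).
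\]
By $(\ref{BK})$, $B_{K}^{2} \lesssim \omega_{K} (1 + \Gamma + \epsilon_{s} \bB)$. Both bounds are trivial for $K$ of the first kind. Take the supremum in $K$, and choose first $\theta$ and then $\epsilon_{s}$ small.\eop

\section{Interaction Morawetz estimate}
The Morawetz estimate needs a density of finite mass, so we truncate at a low frequency where the flux is small.

\begin{definition}[Quiet frequency]
A dyadic number $\lambda$ is quiet on $I$ if $Y_{K}(I) \le \langle K : \lambda \rangle^{1/100}$ for all $K$.
\end{definition}

\noindent In this section $D$ is a large number, and we assume
\begin{equation}\label{HD}
\begin{gathered}
\| u_{K}(t) \|_{L^{2}_{x}}^{2} \le D \ \text{ for all } K \text{ and all } t \in I, \\
\text{every interval } [K, 2^{D} K] \text{ contains a quiet frequency.}
\end{gathered}
\end{equation}
This hypothesis passes to subintervals. We use the envelope $\cE_{K} = C D^{3}$ and weights of order at most $21$, so all constants are absolute. Define
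\[
\nu_{N}(I) = \sum_{K \ge N} (N/K)^{1/10} y_{K}(I),
\]
which is additive in $I$. The aim of the section is the following bound.

\begin{theorem}[High frequencies control low frequencies]\label{tmor}
There is an absolute constant $C_{2}$ such that $(\ref{HD})$ and $\nu_{N}(I) \le 1$ imply
\[
Y_{K}(I) \le D^{C_{2}} \max \big( (N/K)^{20}, (K/N)^{1/10} \big) \quad \text{for all } K.
\]
\end{theorem}

\noindent Fix a weight $\omega$ and a quiet $\lambda \in [2^{-3D}, 2^{-D}]$. Put $\Sigma = 1 + \omega_{1} (\bB + \Gamma)$ and
\[
v = u_{\le 1} - u_{\le \lambda}, \qquad r = \tfrac{1}{6} (u_{\le 1}^{6} - v^{6} - u_{\le 8 \lambda}^{6}), \qquad \tilde{e} = e(v) + r.
\]
Then $M(v) \lesssim D^{2}$. Write $(F | G) = \sup_{h} \int_{I} | \int F G^{h} dx | dt$.

\begin{lemma}[Truncation errors]\label{lband}
We have
\[
\cA \rho(v) = \partial_{x}(j(v) + J_{1}) + G_{1}, \qquad \cA \tilde{e} = \partial_{x}(k(v) + J_{2}) + G_{2}.
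\]
With $f = \partial_{x}^{-1} u_{C_{0}}$, each of the quantities
\[
\| G_{1} \|_{1}, \quad \| G_{2} \|_{1}, \quad (J_{1} | \tilde{e}), \quad (J_{1} | f^{2}), \quad (J_{2} | v^{2}), \quad (r | j(v)), \quad (r | v^{2})
\]
is at most $D^{C} \Sigma$.
\end{lemma}

\pf Let $b = u_{\le \lambda}$ and $w = u_{2 \lambda} + u_{4 \lambda} + u_{8 \lambda}$. With sums over $16 \lambda \le K \le 1$,
\begin{align*}
v^{2} &= u_{\le 1}^{2} - u_{\le 8 \lambda}^{2} + w^{2} - 2 \sum u_{K} b, \\
\tilde{e} &= e(u_{\le 1}) - e(u_{\le 8 \lambda}) + \tfrac{1}{2} w_{x}^{2} - \sum \partial_{x} u_{K} \, b_{x}.
\end{align*}
Apply lemma \ref{lcons} to the first term of each line with the weight $\omega$, and to the next two with the weight $\langle K : \lambda \rangle^{1/100}$. This produces $G_{1}$ and $G_{2}$, with the required bounds. For the density $u_{K} b$, the last two terms of $(\ref{prod})$ have frequency $\sim K$. So they are the derivative of
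\begin{equation}\label{cross}
\cL(b, u, u, u, u, u) + (\lambda/K) \cL(u_{K}, u, u, u, u, u).
\end{equation}
The same holds for $\partial_{x} u_{K} \, b_{x}$. By bilinearity, the quadratic parts of the currents add up to $3 v_{x}^{2}$ and $\frac{3}{2} v_{xx}^{2}$. Hence $J_{1}$ and $J_{2}$ consist of terms of the following three kinds.

\emph{The terms $J$ at frequency one.} These are handled by $(\ref{oct})$.

\emph{The term $2 u_{\le 1} P_{\le 1} H$ in $J_{1}$.} Use $(\ref{hh})$ and $\| u_{L} \tilde{e}^{h} \|_{2} \le D^{C} \alpha_{1,L}$. Against $f^{2}$, use $\alpha_{C_{0}, L}$ when $L \ge C_{0}^{2}$ and $(\ref{oct})$ otherwise.

\emph{The rest.} There are $O(D)$ remaining terms. Each has a factor of frequency $\lesssim \lambda$, or is of the second type in $(\ref{cross})$. For $L \ge C_{0} K$ we have $\| u_{L} u_{K}^{h} \|_{2} \lesssim K^{-1} \alpha_{K,L}$ and $\| u_{L} u_{K}^{h} \|_{\infty} \lesssim D (KL)^{1/2}$. Therefore $\| u_{L} u_{K}^{h} \|_{4}^{2} \lesssim D (K/L)^{1/4} B_{K}$. Putting six other factors in $L^{8}$,
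\[
\Big\| \prod_{i=1}^{8} u_{K_{i}}^{h_{i}} \Big\|_{1} \lesssim D \Big( \frac{K_{\min}}{K_{\max}} \Big)^{1/8} \max_{i} \langle K_{i} : \lambda \rangle^{1/100}.
\]
When $K_{\max} < C_{0} K_{\min}$ this is just H\"older's inequality. The sum over $K_{\min} \lesssim \lambda \lesssim K_{\max}$ is $O(D)$, and the sum over all tuples with $K_{1} = K$ is $O(D \langle K : \lambda \rangle^{1/100})$.

Every monomial in $v^{2}$, $f^{2}$, $j(v)$, and $\tilde{e}$ has a factor of frequency $\gtrsim \lambda$, since $b^{6}$ cancels in $r$. Every monomial in $r$ also has a factor of frequency $\lesssim \lambda$. In a product of twelve factors we bound four other factors, of frequency $\lesssim 1$, in $L^{\infty}$. This estimates all the remaining pairings.\eop

\begin{lemma}[The $L^{8}$ norms control the interaction norms]\label{lL8}
If $\omega_{K} \ge 1$ for all $K$, then $\bB + \Gamma \le D^{C} (1 + \mathbf{y})$, where $\mathbf{y} = \sup_{K} y_{K}/\omega_{K}$.
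\end{lemma}

\pf By $(\ref{BK})$, $\bB \le D^{C} (1 + \Gamma)$. Apply $(\ref{divcurl})$ to $f^{2}$ and $\rho(v^{h})$. Since $\iint f^{2} j(v^{h}) \lesssim \alpha_{1, C_{0}}^{2}$, lemma \ref{lband} and $(\ref{oct})$ give
\[
\sup_{h} \| u_{C_{0}} v^{h} \|_{2}^{2} \le D^{C} \Sigma.
\]
For dyadic $\theta \in [2 \lambda, \frac{1}{2}]$ write $u_{\le C_{0}} = u_{\le \lambda} + P_{\le \theta} v + \sum_{\theta < K \le C_{0}} u_{K}$. We have $\alpha_{\lambda, C_{0}} \le 1$ and $\| P_{\le \theta} v \|_{\infty}^{4} \lesssim D^{2} \theta^{2}$. Hence
\[
\gamma_{C_{0}}^{2} \lesssim 1 + D^{C} \theta^{2} \Sigma + \theta^{-21} \omega_{1} \mathbf{y}.
\]
By scaling this applies at every frequency, so $\Gamma \lesssim 1 + D^{C} \theta^{2} (1 + \Gamma) + \theta^{-21} \mathbf{y}$. Take $\theta$ to be a large negative power of $D$.\eop

\noindent Choose an even function $\chi \sim \langle x \rangle^{-4}$ with $\int \chi = 1$, $|\chi'| + |\chi''| \lesssim \chi$, and $\hat{\chi}$ compactly supported. For example, convolve $\langle x \rangle^{-4}$ with the square of an even, real, band limited Schwartz function and normalize. For $R \ge 1$ put
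\[
\chi_{R} = R^{-1} \chi(\cdot/R), \qquad [F] = \chi_{R} * F, \qquad \{ F \} = (x R^{-1} \chi_{R}) * F.
\]
Then $\partial_{R} [F] = -\partial_{x} \{ F \}$.

\begin{lemma}[Localized monotonicity formula]\label{lmono}
Evaluate $\rho, j, e, k$ at $v$. If $|\vartheta| \le R^{-2}$, then
\[
\int [k][\rho] - [e][j] - \vartheta \big( \{ e \} [\rho] - [e] \{ \rho \} \big) \, dx \ge c \int [e] [v^{6}] \, dx - C R^{-5} M(v)^{2}.
\]
The last term may be omitted if $\vartheta = 0$ and $R \ge C_{1}/\lambda$, where $C_{1}$ is absolute.
\end{lemma}

\pf We may assume $v \ne 0$. Let $m = [v^{2}] > 0$, $a = [v_{x}^{2}]$, $b = [v^{6}]$, and $\bar{a} = [-v v_{xx}] = a - \frac{1}{2} m''$. Put
\[
V = m [v_{xx}^{2}] - \bar{a}^{2}, \qquad W = m [v^{10}] - b^{2}.
\]
At a fixed point $x$, $(F, G) \mapsto [FG](x)$ is an inner product. Apply Cauchy--Schwarz to the components of $-v_{xx}$ and $v^{5}$ orthogonal to $v$. This gives $V, W \ge 0$ and $m [-v^{5} v_{xx}] \ge \bar{a} b - (VW)^{1/2}$. Since $5 [v^{4} v_{x}^{2}] = [-v^{5} v_{xx}] + \frac{1}{6} b''$,
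\[
10 m [v^{4} v_{x}^{2}] \ge \tfrac{15}{2} m [v^{4} v_{x}^{2}] \ge \tfrac{3}{2} \bar{a} b - \tfrac{9}{8} V - \tfrac{1}{2} W + \tfrac{1}{4} m b''.
\]
Also $[e][j] = \frac{3}{2} a^{2} + \frac{4}{3} ab + \frac{5}{18} b^{2}$. Collecting terms and integrating by parts,
\begin{multline}\label{mono1}
\int [k][\rho] - [e][j] \ge \int \tfrac{3}{8} V + \tfrac{1}{6} ab + \tfrac{2}{9} b^{2} \\ + \int \tfrac{3}{2} \bar{a}' m' - \tfrac{3}{8} (m'')^{2} - \tfrac{1}{2} m'' b.
\end{multline}
At the fixed point $x$ let $\kappa = \bar{a}/m$ and $\zeta = -v_{xx} - \kappa v$, so that $m [\zeta^{2}] = V$ there. Then
\[
\bar{a}' = \kappa m' + \chi_{R}' * (\zeta v) = \kappa m' + O(R^{-1} V^{1/2}), \qquad \kappa = a/m + O(R^{-2}).
\]
Bernstein's inequality gives $\| m'' \|_{L^{2}} \lesssim R^{-1} \| m' \|_{L^{2}}$. So the right side of $(\ref{mono1})$ is at least
\begin{equation}\label{mono2}
c \int (V + ab + b^{2}) + \int \Big( \frac{3a}{2m} - \frac{C}{R^{2}} \Big) (m')^{2}.
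\end{equation}
The second integral is at least $-C R^{-5} M(v)^{2}$. Moreover, $v$ has no frequencies below $\lambda$. So $\lambda v$ is the convolution of $v_{x}$ with an integrable, rapidly decreasing kernel at scale $1/\lambda$. For $R \ge 1/\lambda$ this gives $a \gtrsim \lambda^{2} m$. Hence the second integral is nonnegative for $R \ge C_{1}/\lambda$.

For the term with $\vartheta$, write $e = -\frac{1}{2} v v_{xx} + \frac{1}{4} \rho_{xx} + \frac{1}{6} v^{6}$. The contribution of $\rho_{xx}$ integrates to zero, and $\{ -v v_{xx} \} m - \bar{a} \{ \rho \} = m \{ \zeta v \}$. Also $\int \{ v^{6} \} m = -\int b \{ \rho \}$. With $\tilde{m} = (\langle x/R \rangle^{2} \chi_{R}) * \rho$ we obtain
\[
\Big| \int \{ e \} [\rho] - [e] \{ \rho \} \Big| \lesssim \int \tilde{m} (V^{1/2} + b) \lesssim R^{-1/2} M(v) \Big( \int V + b^{2} \Big)^{1/2}.
\]
Multiply by $|\vartheta|$ and absorb the result into $(\ref{mono2})$.\eop

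\noindent Let $2^{-D/4} \le \delta \le 1$. Define $\ell(t) \in [1, \infty]$ to be the least dyadic $\ell \ge 1$ such that some interval of length $\ell$ has $\int e(u_{\le 1}(t)) \ge \delta$.

\begin{proposition}[Concentration of energy]\label{pconc}
$\int_{I} \ell(t)^{-3} dt \le D^{C} \delta^{-10} \Sigma$.
\end{proposition}

\pf The times with $\ell(t) > |I|$ contribute at most $1$. To every other time attach the interval $\{ t' \in I : |t' - t| \le \tau \ell(t) \}$, where $\tau = \delta D^{-C}$. For $\ell = 1, 2, 4, \dots$ in turn, select a maximal family of times with $\ell(t) = \ell$ whose intervals are disjoint from each other and from those already selected. This gives finitely many times $t_{n}$, with scales $\ell_{n}$ and disjoint intervals $I_{n}$ satisfying $|I_{n}| \ge \tau \ell_{n}$. For each time under consideration there is an $n$ with $\ell(t) \gtrsim \ell_{n} + |t - t_{n}|$. Hence
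\[
\int_{I} \ell(t)^{-3} dt \lesssim 1 + \sum \ell_{n}^{-2}.
\]

Let $G$ be the source in the law for $e(u_{\le 1})$ in lemma \ref{lcons}. At most $D^{C} \Sigma/\delta$ indices have $\| G \|_{L^{1}(I_{n} \times \R)} > \delta/4$. Discard them, and let $S$ be the sum of $\ell_{n}^{-2}$ over the rest. The density and the current in that law are $O(D^{C})$ in $L^{1}_{x}$. Testing the law against a bump function shows that, for all $t \in I_{n}$, some interval of length $3 \ell_{n}$ has $\int e(u_{\le 1}) \ge \delta/2$. Since $\| e(v) - e(u_{\le 1}) \|_{L^{1}_{x}} \le D^{C} \lambda^{1/3}$, that interval has $\int e(v) \ge \delta/4$.

Because $v$ has frequency at most $2$, we have $e(v) \le D^{C} \langle \cdot \rangle^{-10} * v^{2}$, and so $[e^{3}] \le D^{C} [v^{6}]$. If $R \le \ell_{n}$, then $\int [e][e^{3}] \ge \int [e]^{4} \gtrsim \delta^{4} \ell_{n}^{-3}$. If $R \ge \ell_{n}$, then $[e] \gtrsim \delta/R$ and $[e^{3}] \gtrsim \delta^{3} \ell_{n}^{-2}/R$ on an interval of length $R$. In both cases
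\begin{equation}\label{gain}
\int [e][v^{6}] dx \ge D^{-C} \delta^{4} \ell_{n}^{-2} \max(R, \ell_{n})^{-1}, \qquad t \in I_{n}.
\end{equation}

For $P \ge 1$ define
\[
R(t) = \min \Big( C_{1}/\lambda, \ \min_{n} (P^{3} \ell_{n}^{3} + |t - t_{n}|)^{1/3} \Big).
\]
Then $|R'| \le R^{-2}$, $R \le 2 P \ell_{n}$ on $I_{n}$, and $\int_{\{ R < C_{1}/\lambda \}} R^{-5} dt \lesssim P^{-2} S$. With averages taken at scale $R(t)$, the Morawetz potential is
\[
\mathcal{M}(t) = \iint_{x < y} [\tilde{e}](x) \, [\rho](y) \, dx dy.
\]
It satisfies $|\mathcal{M}| \le D^{C}$. Up to the terms with $G_{1}$ and $G_{2}$, its derivative is
\[
\int [k + J_{2}][\rho] - [\tilde{e}][j + J_{1}] - R' \big( \{ \tilde{e} \} [\rho] - [\tilde{e}] \{ \rho \} \big) \, dx.
\]
The function $R$ passes through $O(D)$ dyadic ranges, and on each of them the averaging kernels have a common majorant with integral $O(1)$. So by lemma \ref{lband}, the terms with $G_{i}$, $J_{i}$, or $r$ contribute at most $D^{C} \Sigma$ to the time integral. Lemma \ref{lmono} and $(\ref{gain})$ now give
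\[
D^{-C} \delta^{5} P^{-1} S \le D^{C} (\Sigma + P^{-2} S).
\]
Take $P = D^{C'} \delta^{-5}$ with $C'$ large.\eop

\noindent \emph{Proof of theorem \ref{tmor}:} Let $K \le 1$. If $\ell(t) \ge 2$, then $(\ref{GN})$ applies with $\ell = \ell(t)/2$ and $\mu \lesssim \delta K^{-2}$. If $\ell(t) = 1$, use Bernstein's inequality. By proposition \ref{pconc},
\begin{equation}\label{yK}
y_{K} \lesssim \delta^{2} K^{-4} \beta_{K}^{2} + D^{C} \delta^{-10} \Sigma.
\end{equation}

Now normalize $N = 1$ and let $\mathcal{Z} = 1 + \sup_{K \le 1} K^{20} y_{K}$. Since $y_{K} \le K^{1/10}$ for $K \ge 1$, lemma \ref{lL8} gives $Y_{K} \le D^{C} \mathcal{Z} \max(K^{-20}, K^{1/10})$. It remains to bound $\mathcal{Z}$.

Let $1/\theta$ and $L$ be large powers of $D$. For the weight $\max((L/K)^{21}, (K/L)^{1/10})$, lemma \ref{lL8} gives $\bB + \Gamma \le D^{C} (L^{1/10} + L^{-21} \mathcal{Z})$. Use $(\ref{yK})$ with this weight, rescaled so that the truncation is at frequency $L$, and with $\delta = \theta (K/L)^{2}$. For $K \le 1$ we get
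\[
K^{20} y_{K} \le D^{C} \theta^{2} \mathcal{Z} + D^{C} \theta^{-10} L^{20} (L^{1/10} + L^{-21} \mathcal{Z}).
\]
This choice of $\delta$ is allowed unless $K \le 2^{-D/10}$. In that case $(\ref{HD})$ gives $y_{K} \lesssim 2^{D/100} \le K^{-20}$ directly. Choosing first $\theta$ and then $L$, we find $\mathcal{Z} \le \frac{1}{2} \mathcal{Z} + D^{C}$.\eop

\section{Frequency cascades}
We now prove theorem \ref{texp} for smooth solutions. Fix $q$ and $0 < \epsilon \le 1/12$. We may take $A$ as large as we wish, depending on $q$ and $\epsilon$. Set
\[
\eta = A^{-\epsilon}, \qquad \delta = \eta^{5/2}, \qquad d = A^{q} \eta^{-2q}, \qquad D = d^{3}, \qquad Q = 2000.
\]
Let $\Lambda$ be the least dyadic number above $D^{20(C_{2} + 5)}$, and put $m_{l}(t) = M_{\Lambda^{l}}(t)$ for $l \in \mathbf{Z}$. This is nondecreasing in $l$. In the next two lemmas we assume $(\ref{HD})$.

\begin{definition}[Regular interval]
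An interval $I$ is $l$-regular if $\nu_{\Lambda^{l}}(I) \le 1$ and, for $\Lambda^{l} \le K \le \Lambda^{l+1}$, the oscillations of $E_{K}$ and $M_{K}$ on $I$ are at most $\eta^{3}$.
\end{definition}

\noindent On an $(l+1)$-regular interval, theorem \ref{tmor} and lemma \ref{lcons} bound $\nu_{\Lambda^{l}}$ and the total variations of these $E_{K}$ and $M_{K}$ by $D^{C}$. Therefore
\begin{equation}\label{split}
\text{an $(l+1)$-regular interval splits into at most $D^{C}$ $l$-regular intervals.}
\end{equation}
Where there is little mass, we can merge intervals instead.

\begin{lemma}[Barrier]\label{lbar}
Let $I$ be a union of at most $Q$ consecutive $(l+1)$-regular intervals. Suppose that $m_{l+3}(t_{*}) - m_{l-1}(t_{*}) \le \eta^{2}$ for some $t_{*} \in I$. Then $I$ is $l$-regular, and $E_{K} \lesssim \eta^{2}$ on $I$ for $\Lambda^{l} \le K \le \Lambda^{l+1}$.
\end{lemma}

\pf By scaling take $l = -1$. By $(\ref{EK})$ and $(\ref{HD})$, $E_{K}(t_{*}) \lesssim \eta^{2}$ for $\Lambda^{-1} \le K \le \Lambda$. For $1 \le K \le \Lambda$ this persists on $I$, by regularity. Arguing by continuity on subintervals containing $t_{*}$, we may assume that $E_{K}$ oscillates by at most $\eta^{2}$ for $\Lambda^{-1} \le K \le 1$. Since $\eta^{2} \Lambda^{1/10} \ge D^{3}$,
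\[
\cE_{K} = C \eta^{2} \max \big( (\Lambda K)^{-2}, \ 1, \ (K \Lambda^{-1/2})^{1/5} \big)
\]
is then an envelope. Use the weight
\[
\omega_{K} = C^{2} \eta^{4} \max \big( (\Lambda K)^{-s}, \ 1, \ K^{1/5} \big), \qquad s \ge 20.
\]
For $\eta^{1/2} \Lambda^{-1} \le K \le \Lambda^{1/2}$ we have $\cE_{K} \le C \eta$ and $\cE_{K}^{2} \le \omega_{K}$. For the other $K$, theorem \ref{tmor} gives
\[
Y_{K} \le Q D^{C_{2}} \max(K^{-20}, K^{1/10}) \le \omega_{K}.
\]
For large $K$ the last inequality follows from the choice of $\Lambda$. For small $K$ it holds once $\eta^{4 - (s - 20)/2} \ge Q D^{C_{2}} \Lambda^{20}$. Since $D$ and $\Lambda$ are bounded by fixed powers of $1/\eta$, this is true for some $s$ depending only on $q$ and $\epsilon$.

For large $A$, proposition \ref{prec} applies and gives $Y_{K} \lesssim \omega_{K}$. So for $\Lambda^{-1} \le K \le 1$ the total variations of $E_{K}$ and $M_{K}$ are $O(\eta^{4})$. This closes the continuity argument. Finally, $\nu_{1/\Lambda}(I) \le C \eta^{4} + Q \Lambda^{-1/10} \le 1$.\eop

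\begin{lemma}[Counting]\label{lcount}
Let $n_{l}(I)$ be the least number of $l$-regular intervals in a partition of $I$. Then
\[
n_{l}(I) \le \sum_{i \ge 0} 10^{-i} \exp \Big( \delta^{-1} \big( \sup_{I} m_{l+i+2} - \inf_{I} m_{l-1} \big) \Big).
\]
\end{lemma}

\pf We construct partitions $\mathcal{P}_{l}$ into $l$-regular intervals by descending induction. Since $u$ is smooth, we can start from $\mathcal{P}_{l} = \{ I \}$ for a large $l$. Put
\[
H_{l} = \tfrac{1}{4} (m_{l-1} + m_{l} + m_{l+1} + m_{l+2}), \qquad S_{l} = \sum_{I' \in \mathcal{P}_{l}} \sup_{I'} \exp(H_{l}/\delta).
\]
Go through $\mathcal{P}_{l+1}$ from left to right, and let $I'$ be the first interval not yet used.

If $m_{l+3} - m_{l-1} > \eta^{2}$ throughout $I'$, split $I'$ by $(\ref{split})$. On $I'$ we have $H_{l} \le H_{l+1} - \eta^{2}/4$. So the contribution of $I'$ to the sum is multiplied by at most $D^{C} \exp(-\eta^{-1/2}/4) \le 1/10$.

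Otherwise merge $I'$ with the next $Q - 1$ intervals, or with all that remain if there are fewer. The union $I''$ is $l$-regular by lemma \ref{lbar}. The function $\frac{1}{4} (2 m_{l} + m_{l+1} + m_{l+2})$ lies between $H_{l}$ and $H_{l+1}$, and it oscillates by at most $Q \eta^{3} \le \delta$ on $I''$. So $\sup_{I''} H_{l} \le \inf_{I''} H_{l+1} + \delta$. The contribution of a full group is therefore multiplied by at most $3/Q \le 1/10$.

Only the last group can be incomplete. Hence $S_{l} \le \frac{1}{10} S_{l+1} + \sup_{I} \exp(H_{l}/\delta)$. Iterate this, and use $m_{l-1} \le H_{l} \le m_{l+2}$.\eop

\noindent \emph{Proof of theorem \ref{texp} for smooth solutions:} By the symmetry $u(t,x) \mapsto u(-t,-x)$ it suffices to consider $I = [0,T]$. Define
\[
\Theta_{l} = \delta + \sup_{i \ge l} \big( m_{i+1}(0) - \delta (i - l) \big).
\]
Then $\Theta_{l} \ge m_{l+1}(0) + \delta$ and $\Theta_{l+1} \le \Theta_{l} + \delta$. We make a bootstrap argument in $T$. Assume $(\ref{HD})$ and
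\begin{equation}\label{obst}
m_{l}(t) \le \Theta_{l} \quad \text{for all } l \text{ and all } t \in I.
\end{equation}
These hold for small $T$, and the quantities involved are continuous in $T$, uniformly in the frequency. We will improve each hypothesis.\vspace{3mm}

\noindent \textbf{Step 1:} We claim that if $m_{l}(t_{*}) \ge \Theta_{l} - 2 \delta$ for some $t_{*} \in I$, then $I$ is $(l+1)$-regular, and $E_{K} \lesssim \eta^{2}$ on $I$ for $\Lambda^{l+1} \le K \le \Lambda^{l+2}$.

By $(\ref{obst})$, $m_{l+4}(t_{*}) - m_{l}(t_{*}) \le 6 \delta \le \eta^{2}$. Let $I' \subset I$ contain $t_{*}$, and suppose that $m_{l+1}$ oscillates by at most $\delta$ on $I'$. Then
\begin{equation}\label{growth}
\sup_{I'} m_{l+i} - \inf_{I'} m_{l+1} \le (i + 3) \delta, \qquad i \ge 1.
\end{equation}
Lemma \ref{lcount} gives $n_{l+2}(I') \le \sum_{i \ge 0} 10^{-i} \exp(i + 7) < Q$. So lemma \ref{lbar} applies to $I'$, with $l + 1$ in place of $l$. In particular the oscillation of $m_{l+1}$ is at most $\eta^{3} < \delta$. By continuity we may take $I' = I$, which proves the claim.

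If $m_{l}(t_{*}) \ge \Theta_{l} - \delta/2$, the claim would give
\[
m_{l+1}(0) \ge m_{l}(t_{*}) - \eta^{3} \ge m_{l+1}(0) + \delta/2 - \eta^{3},
\]
which is false. So $(\ref{obst})$ improves by $\delta/2$.\vspace{3mm}

\noindent \textbf{Step 2:} Call $l$ good if step 1 applies with $t_{*} = 0$. With $a_{i} = m_{i+1}(0) - m_{i}(0)$, this means that the average of $a_{l}, \dots, a_{i}$ is at most $\delta$ for every $i \ge l$. We have $\| a \|_{\ell^{q/2}} \lesssim A^{2} \log \Lambda$. By the weak type maximal inequality, the number of indices that are not good is at most $C (A^{2} \delta^{-1} \log \Lambda)^{q/2} \le d$.

Let $\Lambda^{n} \le K < \Lambda^{n+1}$. There is a good $l$ with $n - 3 - d \le l \le n - 3$, and $(\ref{growth})$ holds for it on all of $I$. Therefore
\[
\| u_{K}(t) \|_{L^{2}_{x}}^{2} \le m_{n+2}(t) - m_{n-1}(t) \le (d + 8) \delta \le d.
\]
This improves the first line of $(\ref{HD})$. Also $n_{n}(I) \lesssim \exp(d)$ by lemma \ref{lcount} and $(\ref{growth})$. So by theorem \ref{tmor},
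\begin{equation}\label{crude}
Y_{K} \le \exp(2d) \quad \text{for all } K.
\end{equation}

\noindent \textbf{Step 3:} Now use the envelope $\cE_{K} = \sup_{L} \langle K : L \rangle^{-1/10} \sup_{I} E_{L}$, and let $\cH = \{ K : \cE_{K} > \eta \}$. We know that $E_{L} \lesssim D^{3}$ for all $L$, and that $E_{L} \lesssim \eta^{2}$ for all but $O(d \log D)$ values of $L$, which lie in at most $d$ blocks. So $\# \cH \lesssim d \log D$. By $(\ref{crude})$ and proposition \ref{prec},
\begin{equation}\label{fine}
Y_{K} \lesssim \omega_{K} = \cE_{K}^{2} + \tau_{K}, \qquad \tau_{K} = \exp(2d) \sum_{L \in \cH} \langle K : L \rangle^{-1/5}.
\end{equation}
Let $\cH'$ be the set of $K$ within a factor $2^{20d}$ of $\cH$. Then $\sum_{K \notin \cH'} \tau_{K} \le \eta$, so $Y_{K} \le 1/2$ outside $\cH'$. If $\lambda$ is not within a factor $2^{400d}$ of $\cH'$, then this and $(\ref{crude})$ give $Y_{K} \le \frac{1}{2} \langle K : \lambda \rangle^{1/100}$ for all $K$. Only $O(d^{2} \log D) \le D/2$ values of $\lambda$ are excluded. This improves the second line of $(\ref{HD})$ and closes the bootstrap.\vspace{3mm}

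\noindent \textbf{Step 4:} For $K \notin \cH'$, lemma \ref{lcons} and $(\ref{fine})$ give
\[
\sup_{I} E_{K} \le E_{K}(0) + C \eta \cE_{K} + C \tau_{K}.
\]
For $K \in \cH'$ use $E_{K} \lesssim D^{3}$. By $(\ref{EK})$ and Young's inequality,
\[
\| \cE \|_{\ell^{q/2}} \lesssim A^{6} + D^{4} + \eta \| \cE \|_{\ell^{q/2}}.
\]
The left side is finite because $u$ is smooth, so it is $O(D^{4})$. Hence $\| u(t) \|_{\Bq} \lesssim D^{2} \le A^{7q}$. By $(\ref{L8})$ and $(\ref{fine})$, $\| u_{K} \|_{8} \lesssim \omega_{K}^{1/4}$, and the $\ell^{q}$ norm of this sequence is $O(\exp(d))$. These bounds do not depend on $T$. Since $d = A^{q + 2q\epsilon}$ and $\epsilon$ is arbitrarily small, $(\ref{explicit})$ follows.\eop

\section{Scattering}
A small $L^{8}$ norm does not force a small scattering size, because of the highly oscillatory solutions studied in \cite{Tao} and \cite{KKSV}. It does imply that separated frequencies interact weakly. We use this to split the solution into a part of finite mass and a small part.

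\begin{proposition}[Decoupling]\label{pdec}
For each $A_{1}$ there are $S < \infty$ and $\delta > 0$ with the following property. If $u$ is a solution on $I = [t_{0}, t_{1}]$ with $\| u(t_{0}) \|_{\Bq} \le A_{1}$ and $\sup_{K} \| u_{K} \|_{L^{8}(I \times \R)} \le \delta$, then $\| u \|_{Z^{q}(I)} \le S$.
\end{proposition}

\pf The number $S = S(A_{1})$ is fixed at the end. By continuity we may assume $\| u \|_{Z^{q}(I)} \le 2S$, so that $\| u \|_{X^{q}(I)} \le C_{S}$. The set $\cH = \{ K : \| u_{K}(t_{0}) \|_{L^{2}} > \epsilon_{0} \}$ has at most $(A_{1}/\epsilon_{0})^{q}$ elements. For $2 \le \tau \le 3$ let $\Pi_{\tau}$ be the sharp Fourier projection onto
\[
\bigcup_{K \in \cH} \{ K/\tau \le |\xi| \le \tau K \}.
\]
Projections onto disjoint sets are square summable in $U^{2}$, as one checks on atoms. So for small $\sigma$ there is a $\tau$ with $\| (\Pi_{\tau + 2\sigma} - \Pi_{\tau}) u \|_{X^{q}} \le C_{S} \sigma^{1/2}$. Put
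\[
\Pi^{-} = \Pi_{\tau + \sigma}, \quad \Pi^{+} = 1 - \Pi^{-}, \quad u^{\pm} = \Pi^{\pm} u,
\]
and let $v^{-} = \Pi_{\tau} u$ and $v^{+} = (1 - \Pi_{\tau + 2\sigma}) u$. Then $u^{\pm}$ solves $(\ref{gkdv})$ with a forcing term. By $(\ref{quint})$, up to an error of size $C_{S} \sigma^{1/2}$ in $DX^{q}$, that term is
\[
\partial_{x} \Pi^{\pm} \big( (v^{+} + v^{-})^{5} - (v^{\pm})^{5} \big) - \partial_{x} \Pi^{\mp} (v^{\pm})^{5}.
\]
Expand the powers and decompose dyadically. In every term, the output frequency $\xi$ and one of the input frequencies $\xi'$ lie on opposite sides of the gap. Thus for some $K \in \cH$, one of them is of size $\sim K$ and $|\xi^{2} - \xi'^{2}| \gtrsim \sigma K^{2}$. The terms with $K_{\max} > \Lambda K_{\min}$ contribute at most $C_{S} \Lambda^{-1/48}$, by lemma \ref{lquint}. The number of remaining terms is bounded in terms of $A_{1}$ and $\Lambda$. In each of them rescale so that $K = 1$.

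For free waves $f$, $g$ whose frequencies are separated in this way, Plancherel's theorem gives $\| fg \|_{2} \lesssim \sigma^{-1/2} \| f(0) \|_{L^{2}} \| g(0) \|_{L^{2}}$. Interpolate with the $L^{3}$ bound from $(\ref{emb})$, and pass to $U^{5/2}$ atoms. This gives
\[
\| fg \|_{5/2} \lesssim_{\sigma, \Lambda} \| f \|_{V^{2}} \| g \|_{V^{2}}.
\]
Apply this to the dual function and the separated input. Put the other four inputs in $L^{20/3}$. Interpolating between $L^{6}$ and $L^{8}$, where the sharp projections are bounded, each has norm $O_{S, \Lambda}(\delta^{2/5})$. So the forcing terms are bounded in $DX^{q}$ by
\[
C_{S} (\sigma^{1/2} + \Lambda^{-1/48}) + C_{S, \sigma, \Lambda} \, \delta^{8/5}.
\]

Now $M(u^{-}(t_{0})) \le C(A_{1})$ and $\sup_{K} \| P_{K} u^{+}(t_{0}) \|_{L^{2}} \le \epsilon_{0}$. By parts 3 and 4 of theorem \ref{tloc}, the exact solutions with these two data have $Z^{q}$ norm at most some $S_{0}(A_{1})$. Set $S = 2 S_{0} + 2$, then choose $\sigma$ and $\Lambda$, and finally $\delta$. Part 2 of theorem \ref{tloc} gives $\| u^{\pm} \|_{Z^{q}(I)} \le S_{0} + 1$. Hence $\| u \|_{Z^{q}(I)} \le S$.\eop

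\noindent \emph{Proof of theorems \ref{tmain} and \ref{texp}:} Let $\| u_{0} \|_{\Bq} \le A$, and suppose first that $u_{0} \in H^{\infty}$. By $(\ref{explicit})$, $\sup_{t} \| u(t) \|_{\Bq} \le A_{1}(A)$. The quantity $\sum_{K} \| u_{K} \|_{L^{8}(I \times \R)}^{\max(q, 8)}$ is continuous and superadditive in $I$, and it is bounded by $(\ref{explicit})$. So every compact interval splits into at most $C(A)$ intervals to which proposition \ref{pdec} applies. This proves $(\ref{main})$ for smooth data.

For general $u_{0}$, the functions $(P_{\le N} - P_{\le 1/N}) u_{0}$ lie in $H^{\infty}$, have norm at most $A$, and converge to $u_{0}$ in $\Bq$. By part 2 of theorem \ref{tloc}, the corresponding solutions converge in $X^{q}(\R)$. The limit is a global solution satisfying $(\ref{main})$ and $(\ref{explicit})$. Uniqueness, continuous dependence, and scattering follow from theorem \ref{tloc}, and $(\ref{main5})$ follows from lemma \ref{lquint}.\eop

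\end{document}
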